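\documentclass[openany]{amsbook}
\usepackage{mathtools,amssymb,booktabs}
\numberwithin{equation}{chapter}
\numberwithin{section}{chapter}
\numberwithin{table}{chapter}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Var}{Var}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\EE}{\mathbb E}
\newcommand{\bA}{\mathbf A}
\newcommand{\bw}{\mathbf w}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\allowdisplaybreaks

\title{Achieving Capacity at the Optimal Pace\\with Polynomial Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frontmatter
\maketitle

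\chapter*{Abstract}

Over any discrete memoryless channel, polar codes with large kernels attain block error probability $\exp(-N^\pi)$ at a rate $N^{-\rho}$ below capacity whenever $\pi+2\rho<1$. If the channel has positive dispersion, no code does so when $\pi+2\rho>1$. Erasure channels aside, the line in between was out of reach of efficient decoders.

I show that this line can be reached with polynomial complexity. For every discrete memoryless channel, every block length $N$, and every $\varepsilon\le1/2$, there is a code with block error probability at most $\varepsilon$, gap to capacity $O(\sqrt{\ln(1/\varepsilon)/N})$, and encoding and decoding complexity $\poly(N)$. The gap is that of random codes up to a constant factor. In particular, the scaling exponent is exactly $2$.

The codes rest on two ingredients. One is a superposition code whose power allocation exactly matches the channel. The other is a recursion of bounded depth that recovers the rate given up to keep the iterative decoder stable.

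\mainmatter

\chapter{Introduction}

Shannon's theorem gives the capacity $C$ of a channel, and its refinements tell how fast codes can approach $C$. Suppose the channel has dispersion $V_W>0$. At a fixed block error probability $P_{\mathrm e}<1/2$, the best rate $R$ satisfies $C-R\asymp N^{-1/2}$ \cite{Strassen,PPV}. At $P_{\mathrm e}=\exp(-N^\pi)$ with $0<\pi<1$, it satisfies $C-R\sim\sqrt{2V_WN^{\pi-1}}$ \cite{AW,PV}. These rates are attained by random codes, for which no efficient decoder is known.

Efficient codes have come close. Polar codes have a polynomially small gap \cite{GX,HAU}. Large kernels bring the gap down to $N^{-1/2+\alpha}$, for any fixed $\alpha>0$, over erasure channels \cite{FHMV} and over binary symmetric-output channels \cite{GRY}. The strongest statement I know is the main theorem of Wang's dissertation \cite{Wang}, obtained with Duursma \cite{WD}. It says that over any discrete memoryless channel (DMC), $P_{\mathrm e}\le\exp(-N^\pi)$ and $C-R\le N^{-\rho}$ are attainable with complexity $O(N\log N)$ whenever $\pi+2\rho<1$. That analysis loses a factor at each of an unbounded number of polarization steps, so it does not reach the hypotenuse $\pi+2\rho=1$. The present paper does.

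\begin{thm}[Optimal pace, polynomial complexity]\label{thm:main}
There is an absolute constant $K_0$, and for every DMC $W$ there is a constant $K$, such that the following holds. For every $N\ge1$ and $0<\varepsilon\le1/2$, there is a code of block length $N$ over $W$ with
\[P_{\mathrm e}\le\varepsilon\qquad\text{and}\qquad R\ge C-K\sqrt{\frac{\ln(1/\varepsilon)}N},\]
whose encoder and decoder are Boolean circuits of size at most $KN^{K_0}$.
\end{thm}

As in \cite{Wang}, $P_{\mathrm e}$ refers to a uniformly random message, and the code is selected from a random ensemble.

\begin{cor}[Hypotenuse included]
Over any DMC, codes of polynomial complexity attain each of the following:
\begin{itemize}
\item $P_{\mathrm e}\le\exp(-N^\pi)$ and $C-R=O(N^{-\rho})$, for any $\pi,\rho\ge0$ with $\pi+2\rho=1$;
\item block length $O((C-R)^{-2})$, at any fixed $P_{\mathrm e}>0$;
\item $P_{\mathrm e}\le2\exp(-N(C-R)^2/K^2)$, for all $N$ and all $R<C$.
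\end{itemize}
\end{cor}

When $V_W>0$, the converses quoted above show that the first two items are optimal up to the constant (for $\pi<1$ and $P_{\mathrm e}<1/2$). The theorem has two limitations. The constant $K$ is not the one dictated by the dispersion. Also, $K_0$ is very large, so polar codes remain much faster strictly inside the triangle. See Table~\ref{tab:compare}.

\begin{table}[h]
\caption{Error, gap, and complexity of some capacity-achieving codes.}\label{tab:compare}
\centering\small
\begin{tabular}{lllll}
\toprule
Code&Channel&Error&Gap&Complexity\\
\midrule
random&DMC&$e^{-N^\pi}$&$O(N^{-(1-\pi)/2})$&$e^{O(N)}$\\
polar \cite{FHMV}&erasure&fixed&$N^{-1/2+\alpha}$&$O(N\log N)$\\
polar \cite{GRY}&binary, symmetric&$e^{-N^{\alpha}}$&$N^{-1/2+18\alpha}$&$O(N\log N)$\\
polar \cite{Wang,WD}&DMC&$e^{-N^\pi}$&$N^{-(1-\pi)/2+\alpha}$&$O(N\log N)$\\
Theorem~\ref{thm:main}&DMC&$e^{-N^\pi}$&$O(N^{-(1-\pi)/2})$&$\poly(N)$\\
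\bottomrule
\end{tabular}
\end{table}

\section{Organization of the Paper}

A codeword will be a quantization of $Aw+\zeta$. Here $A$ is a Gaussian matrix, $w$ is a vector of message bits with unequal powers, and $\zeta$ is a stack of weak interfering layers.

Chapter~\ref{cha:curve} chooses the powers so that iterative decoding of $w$ is exactly critical. It then removes a fraction of about $1/\chi$ of the bits, which turns the iteration into a contraction. Here $\chi$ is a small power of the inverse gap.

Chapter~\ref{cha:tree} hands the removed rate to the layers. About $T$ layers carry most of it, each at an effective length of about $N/\chi T$. Their square-root penalties add up to about $\sqrt{NT/\chi}$, which is far below $\sqrt N$ when $T=\sqrt\chi$. However, the channel seen by a layer improves while that layer is being decoded, and we cannot afford to ignore the improvement. So each layer is itself a code of the same kind, whose partial estimates are fed back. This recursion has bounded depth.

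Chapter~\ref{cha:node} analyzes the iteration at one node of the recursion. It runs for polynomially many rounds, and the analysis loses no logarithmic factor. Chapter~\ref{cha:whole} connects the nodes and proves Theorem~\ref{thm:main}.

\section{Borrowed Ideas}

Gaussian superposition codes with power allocation are due to Barron and Joseph \cite{JB}. They were paired with message passing in \cite{RGV} and carried to general channels in \cite{BDM}, using the algorithm of \cite{Rangan}. These works do not give a polynomially small gap. My iteration orthogonalizes its iterates, as the decoder of Barron and Cho \cite{BC} does. Its analysis uses the Gaussian conditioning of \cite{Bolthausen,BM}. Li and Wei \cite{LW} tracked polynomially many rounds of message passing in another model.

The principle that matched transfer curves achieve capacity comes from erasure codes \cite{LMSS}. Its mean-square-error form is in \cite{BN,LLMP} and rests on \cite{GSV}. Dithered periodic quantizers appear in \cite{Boufounos}, layering is rate splitting \cite{RU}, and the last few errors are removed by expander codes \cite{SS}. What I add is the exact matching, the recursion with feedback, and the sharp fluctuation analysis.

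\chapter{Taps and Matched Curves}\label{cha:curve}

This chapter defines two curves. One describes the information that the channel supplies, and the other describes what the message bits demand.

\section{Problem Setup and Conventions}

Information is measured in nats. Fix $W$ with $C>0$ and a capacity-achieving input distribution $Q$, and discard the unused input symbols. Let $E\ge1$ and $g\coloneqq\sqrt{E/NC}$. The goal is error $O(e^{-E})$ at gap $O(g)$. This is trivial unless $g$ is below a constant of our choice, so assume that it is.

The letter $K$ denotes constants that depend only on $W$, as do the constants in $O(\cdot)$ and $\asymp$. The constants in $O(\alpha)$ and the exponents in $\poly(N)$ are absolute. The notation $o(\cdot)$ refers to $g\to0$. The letter $Z$ denotes a standard Gaussian scalar or vector.

Let $\alpha>0$ be a small absolute constant. Put $L\coloneqq\lceil200/\alpha^4\rceil$, $\tau\coloneqq\alpha^4/200L$, $\kappa\coloneqq g^{10}$, and
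\[\chi_1\coloneqq g^{-\alpha^2},\quad T_1\coloneqq\sqrt{\chi_1},\quad \chi_j\coloneqq T_j\coloneqq g^{-(2L-j)\tau}\ \ (2\le j\le L),\quad E'\coloneqq\chi_2E.\]
Note that $\chi_{j+1}/T_j\le g^\tau$. An event is \emph{negligible} if its probability is at most $\exp(-E'/K)$. Since $\ln N=o(E')$, a union of $\poly(N)$ negligible events is negligible.

The code will be a tree. Each node has a depth $j$, a length $m$, a \emph{size} $\cN$, and an exponent $H$.
\begin{itemize}
\item The root has $j=1$, $m=N$, $\cN=NC$, and $H=E$. Its channel is $W$, with input distribution $Q$.
\item Every other node is called \emph{inner}. It has a reference signal-to-noise ratio (SNR) $s_0\asymp\kappa$, size $\cN=ms_0/2\le NC$, and $H=E'$. We study it over a fictitious channel $y=\sqrt s\,x+Z$ with $s\asymp\kappa$, where $Q$ is uniform on $\{\pm1\}$.
\end{itemize}
Put $\delta\coloneqq\sqrt{H/\cN}\ge g$. A node is \emph{alive} if $j\le L$ and $\chi_j\le\delta^{-\alpha^2}$. The root is alive. At an alive node, write $\chi,T$ for $\chi_j,T_j$, and put
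\[B\coloneqq\chi^{10/\alpha},\qquad J\coloneqq[\delta^{3/(2\alpha)},\delta^{-3/(2\alpha)}].\]
We have $H\le E'\le\sqrt T\,H\le\chi H$.

The letter $\Lambda$ denotes a factor $\delta^{-O(\alpha)}$ that may change from place to place. Thus $K,\chi,T,B,\ln(1/g)\le\Lambda$ and $\ln N\le\Lambda H$. The factor is enlarged a bounded number of times, so we can choose $\alpha$ to make every $\Lambda$ at most $\delta^{-1/100}$.

For the rest of this chapter, fix an alive node.

\section{Taps and the Supply Curve}

Cut the circle $\mathbb R/\mathbb Z$ into arcs of lengths $Q(x)$, and let $q$ map each point to the label of its arc.

\begin{dfn}
A \emph{tap} has a random frequency $\omega>0$, with $\ln\omega^2$ of density $\mu(t)\coloneqq(\alpha/\pi)\sech(\alpha t)$, and an independent uniform dither $\theta\in\mathbb R/\mathbb Z$. On input $z\in\mathbb R$, it forms the phase $\vartheta\coloneqq\omega z+\theta$. It transmits $x=q(\vartheta)$ with probability $1-\kappa$, and an independent sample of $Q$ otherwise. The channel output is $y$.
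\end{dfn}

Thanks to the dither, $(\omega,\vartheta,x,y)$ is independent of $z$. Suppose $z=p+r$, where $r$ is centered Gaussian of variance $v$ and independent of $(p,\omega,\theta)$. Define
\[S_v(p)\coloneqq\EE[r/v\mid p,\omega,\theta,y]\qquad\text{and, at inner nodes,}\qquad \hat x_v(p)\coloneqq\EE[x\mid p,\omega,\theta,y].\]
Let $a\coloneqq1$ at the root and $a\coloneqq|\tanh(\sqrt s\,y)|$ at inner nodes. In both cases $m\EE a^2\le K\cN$.

\begin{lem}[Taps are smooth]\label{lem:tap}
For fixed $(\omega,\vartheta,y)$, regard $S$ and $\hat x$ as functions of $(r,v)$. Then
\[v^{1/2}|S|+v|\partial_rS|+v^{3/2}|\partial_vS|\le\Lambda a,\qquad v^{1/2}|\partial_r\hat x|+v|\partial_v\hat x|\le\Lambda.\]
Moreover, the posterior law of $r/\sqrt v$ has sub-Gaussian norm at most $\Lambda$.
\end{lem}

\begin{proof}
Let $\mathsf L(\vartheta)$ be the likelihood of $y$. Its maximum is at most $K/\kappa$ times its minimum. So the posterior density of $r/\sqrt v$ is at most $K/\kappa$ times the Gaussian density, and its sub-Gaussian norm is $O(\sqrt{\ln(1/\kappa)})$.

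Put $\mathsf L_v(p)\coloneqq\EE_Z\mathsf L(\omega(p+\sqrt vZ)+\theta)$. Then $S=\partial_p\ln\mathsf L_v$ and $\partial_v\mathsf L_v=\partial_p^2\mathsf L_v/2$. For $1\le i\le3$, the ratio $v^{i/2}\partial_p^i\mathsf L_v/\mathsf L_v$ is the posterior mean of a Hermite polynomial, so its absolute value is at most $\Lambda$. At an inner node, $\mathsf L$ is proportional to $1\pm(1-\kappa)aq$, so the ratio is $O(a)$ when $a\le1/2$. This proves the bounds on $S$. Finally, $\hat x$ is a quotient whose denominator is $\mathsf L_v$ and whose numerator is the Gaussian smoothing of a function dominated by $\mathsf L$. The same argument applies to it.
\end{proof}

The \emph{supply curve} of the node is $\Gamma(v)\coloneqq m\EE S_v^2$. Differentiating the entropy of $y$ along the heat flow gives de Bruijn's identity
\[\Gamma(v)=2m\,\iota'(v),\qquad\iota(v)\coloneqq I(x;y\mid p,\omega,\theta).\]
At inner nodes, also put $M(v)\coloneqq m\EE\Var(x\mid p,\omega,\theta)$. The \emph{reference curve} is $\Gamma_0\coloneqq\Gamma$ at the root and $\Gamma_0\coloneqq s_0M'$ at inner nodes. Put $n(v)\coloneqq v\Gamma_0(v)$.

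\begin{lem}[Shape of supply]\label{lem:supply}
We have $n(v)\asymp\cN e^{-\alpha|\ln v|}$. The function $x\mapsto\ln n(e^x)$ extends holomorphically to $|\Im x|\le10$, with derivative $O(\alpha)$. At an inner node, on $J$, the function $\Gamma$ and its first two derivatives agree with those of $(s/s_0)\Gamma_0$ up to a factor $1+O(g^8)$.
\end{lem}

\begin{proof}
Let $\jmath(t)$ be the value of $2m\iota$ (at the root) or of $s_0M$ (elsewhere) when $\omega=1$ and $v=e^t$. It is nondecreasing by data processing, and its total increase is $\asymp\cN$. On average, the law of $x$ given $(p,\theta)$ is within total variation $Ke^{-|t|/2}$ of its limit as $t\to\pm\infty$. So $\jmath(t)$ is within $K\cN e^{-|t|/4}$ of the corresponding limit. By scaling,
\[n(e^x)=\int\mu(t-x)\,\mathrm d\jmath(t).\]
This gives the first claim. On the strip we have $\mu(x)=(1+O(\alpha))\mu(\Re x)$ and $|\mu'(x)|\le O(\alpha)\mu(\Re x)$, which gives the second.

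For a binary input of any bias, the mutual information at SNR $s$ is $(s/2)\Var x+O(s^2)$. Integrating by parts in the display, we see that $v\Gamma-(s/s_0)n$ and its first two derivatives in $\ln v$ are $O(ms^2)=O(\kappa\cN)$. On $J$ we have $n\ge g^{3/2}\cN/K$, and the last claim follows.
\end{proof}

In particular, $v\Gamma_0'/\Gamma_0=-1+O(\alpha)$ and $v^2\Gamma_0''/\Gamma_0=2+O(\alpha)$. So $\Gamma_0$ is a decreasing bijection of $(0,\infty)$. Let $V_0$ be its inverse.

\section{The Demand Curve}

Let $\mmse(\gamma)$ be the least mean square error in estimating a uniform sign at SNR $\gamma$. Then $\int_0^\infty\mmse=2\ln2$ \cite{GSV}. A change of measure and the Fourier transform of $\sech$ give
\begin{equation}\label{eq:mmse}
\mmse(\gamma)=e^{-\gamma/2}\,\EE\sech(\sqrt\gamma Z)=\int_0^\infty e^{-\gamma(1+r^2)/2}\sech(\pi r/2)\,\mathrm dr.
\end{equation}
A bit $\pm\sqrt P$ has error $P\mmse(P\gamma)$. The next lemma says that a mixture of such bits demands exactly what the taps supply.

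\begin{lem}[Exact matching]\label{lem:match}
There is a positive function $\nu$ with $\nu(t)\asymp e^tV_0(e^t)\le K\cN$ such that
\[V_0(\gamma)=\int_{\mathbb R} e^{-t}\mmse(e^{-t}\gamma)\,\nu(t)\,\mathrm dt\qquad\text{for all }\gamma>0.\]
\end{lem}

\begin{proof}
Put $\mathsf n(t)\coloneqq e^tV_0(e^t)$ and $\mathsf k(t)\coloneqq e^t\mmse(e^t)$. We must solve $\mathsf k*\nu=\mathsf n$.

(Extend $\mathsf n$.) We have $\mathsf n(t)=n(e^x)$, where $x=\ln n(e^x)-t$. For $|\Im t|\le5$, the right-hand side of this equation is a contraction of the strip $|\Im x|\le10$. So $\mathsf n$ is bounded and holomorphic on $|\Im t|\le5$, and $|\mathsf n'/\mathsf n|=O(\alpha)$ there.

(Bound the transform of $\mathsf k$.) Write $\hat f(z)\coloneqq\int f(t)e^{zt}\,\mathrm dt$, and let $|\Re z|\le1/2$. By \eqref{eq:mmse}, with $r=\sqrt{e^u-1}$ and with $z!$ denoting Euler's factorial,
\[\hat{\mathsf k}(z)=2^z\,z!\int_0^\infty e^{-iu\Im z}\,\mathsf q(u)\,\mathrm du,\qquad\mathsf q(u)\coloneqq e^{-u\Re z}\,\frac{\sech(\pi r/2)}r.\]
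The function $\mathsf q$ is decreasing, and $-\mathsf q'$ is bounded below on $[1,2]$. For $\xi>0$,
\[\int_0^\infty\mathsf q(u)\sin(\xi u)\,\mathrm du=\frac1\xi\int_0^\infty(1-\cos\xi u)(-\mathsf q'(u))\,\mathrm du.\]
This is positive, and it is at least a constant times $1/\xi$ when $\xi\ge1$. So $\hat{\mathsf k}$ has no zero on the strip. By Stirling's formula, $|\hat{\mathsf k}(z)|$ is at least a constant times $e^{-2|\Im z|}$.

(Deconvolve.) The function $1/(\hat{\mathsf k}(z)\cos3z)$ is therefore holomorphic and $O(e^{-|\Im z|})$ on the strip. It is the transform of a real function $\varrho$ with $|\varrho(t)|=O(e^{-|t|/2})$ and $\int\varrho=1/(2\ln2)$. All these constants are absolute. Moreover, $(\mathsf k*\varrho)(t)=\frac16\sech(\pi t/6)$, which is the Poisson kernel from the boundary of the strip $|\Im t|\le3$ to its axis. Hence $\nu\coloneqq\varrho*\Re\,\mathsf n(\cdot+3i)$ solves the equation. Since $|\mathsf n'/\mathsf n|=O(\alpha)$, we get $\nu=(1+O(\alpha))\,\mathsf n/(2\ln2)$.
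\end{proof}

Restrict the measure $(1-3/\chi)\nu(t)\,\mathrm dt$ to $|t-\ln\cN|\le\ln B$. Choose points $t_1,\dots,t_\ell$ in this interval whose counting function is within $1$ of the distribution function of that measure. The node will carry $\ell\asymp\cN$ bits, with powers $P_i\coloneqq e^{-t_i}\in[1/(B\cN),B/\cN]$. Its \emph{demand curve} is
\[V(\gamma)\coloneqq\sum_{i=1}^\ell P_i\mmse(P_i\gamma).\]
Note that $V(0)\le KB$ and $\int_0^\infty V=2\ell\ln2$.

Call a curve $\Gamma$ \emph{admissible} if $\Gamma/\Gamma_0$ and $\Gamma'/\Gamma_0'$ are both $1+o(1/\chi)$ on $J$. For such a curve put
\[\Sigma(v)\coloneqq v-V(\Gamma(v)).\]
Under interference of variance $u$, the decoder will settle at residual variance $\Sigma^{-1}(u)$.

\begin{lem}[Contraction]\label{lem:contract}
Let $\Gamma$ be admissible and $v\in J$. Then $\Sigma'(v)$ and $\Sigma(v)/v$ lie in $[1/\chi,1]$. If $B^{-1/2}\le v\le B^{1/2}$, then $\Sigma(v)\le Kv/\chi$. If $v\le KB^{-2}$, then $V(\Gamma(v))\le\delta^{10}v$.
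\end{lem}

\begin{proof}
Let $\gamma=\Gamma(v)$. Replacing the measure by points changes $V$ by $O(1/\gamma)$ and $V'$ by $O(1/\gamma^2)$. Relative to $V_0$ and $V_0'$, this is $O(1/n(v))=O(\sqrt\delta)$. So $V\le(1-2/\chi)V_0$ and $|V'|\le(1-2/\chi)|V_0'|$. Together with admissibility, this gives the first claim.

In the middle range, the omitted small powers contribute $O(1/B)$ to $V_0$. The omitted large powers contribute $O(\cN^2/(B\gamma^2))$. Both are $O(vB^{-1/3})$, which gives the second claim. In the last range, $P_i\gamma\ge\sqrt B$ for all $i$, and we use $\mmse(x)\le e^{-x/2}$.
\end{proof}

The next chapter assigns the missing rate to the children of the node.

\chapter{The Code Tree}\label{cha:tree}

\section{Actual Code Construction}

The tree is designed from the root downward. An inner node of depth $j$ receives from its parent a nonincreasing \emph{gain function} $G$ on $[0,m]$ with
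\begin{equation}\label{eq:gain}
s_0\coloneqq G(m)\asymp\kappa,\qquad|G'|\le Ks_0/(mT_{j-1}).
\end{equation}
Extend $G$ by a constant to the right of $m$. It is a promise: once the node estimates its codeword with squared error $\xi$, the parent can offer it SNR $G(\xi)$. The \emph{budget} of an inner node is $\cC\coloneqq\frac12\int_0^mG\le2\cN$. The budget of the root is $\cC\coloneqq NC$.

A node that is not alive has no bits and no children, and its codeword is all ones. An alive node has the \emph{design curve}
\[\Gamma_*\coloneqq\Gamma_0\ \text{ at the root},\qquad\Gamma_*(v)\coloneqq G\bigl(M(v)+\chi^3\delta m\bigr)M'(v)\ \text{ elsewhere}.\]
This curve is admissible, because $vM'\le Km$ and $\chi_j/T_{j-1}\le g^\tau$. Let $\Sigma_*$ be the corresponding $\Sigma$. Define \emph{cuts} by
\[v^{(0)}\coloneqq\delta^{-1/\alpha},\qquad u^{(k)}=\Sigma_*(v^{(k)}),\qquad u^{(k+1)}\coloneqq u^{(k)}-\frac{v^{(k)}}{\chi T}.\]
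Each step multiplies $u^{(k)}$ and $v^{(k)}$ by at least $1-1/T$. Let $k_0$ be the first index with $v^{(k)}<B^{-2}$, and let $k_1$ be the first with $v^{(k)}<\delta^{1/\alpha}$. For $k<k_1$, \emph{layer} $k$ is the interval $[u^{(k+1)},u^{(k)}]$. It belongs to \emph{epoch} $\lceil\ln v^{(k)}\rceil$. Put
\[h(v)\coloneqq2+|\ln v|+\ln(1+m/\cN),\quad\sigma(v)\coloneqq h(v)\sqrt{H/n(v)},\quad\beta_k\coloneqq\chi\sigma(v^{(k)}).\]
At the cuts, $\delta/K\le\sigma\le\delta^{0.4}$.

Layer $k$ is given to a child with length, power, and gain function
\begin{gather*}
m_k\coloneqq\bigl\lceil\Gamma_*(v^{(k)})(u^{(k)}-u^{(k+1)})/\kappa\bigr\rceil,\qquad p_k\coloneqq(u^{(k)}-u^{(k+1)})/m_k,\\
G_k(\xi)\coloneqq(1-K_1\beta_k)\,p_k\,\Gamma_*\bigl(\Sigma_*^{-1}(u^{(k+1)}+p_k\xi)\bigr).
\end{gather*}
The constant $K_1$ is fixed in Chapter~\ref{cha:whole}. By Lemma~\ref{lem:contract}, $G_k$ obeys \eqref{eq:gain}. The child has size $\cN_k\asymp n(v^{(k)})/(\chi T)$. The whole tree has $\poly(N)$ nodes, each of length $\poly(N)$.

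Encoding goes from the leaves upward. An alive node has independent uniform bits $w_i=\pm\sqrt{P_i}$, and standard Gaussian matrices $A$ of shape $m\times\ell$ and $A_k$ of shape $m\times m_k$. From the codewords $x^{(k)}\in\{\pm1\}^{m_k}$ of its children, it forms
\[\zeta(u^{(k)})\coloneqq\sqrt{u^{(k_1)}}\,Z+\sum_{k\le i<k_1}\sqrt{p_i}\,A_ix^{(i)},\qquad z\coloneqq Aw+\zeta(u^{(0)}).\]
It feeds the coordinates of $z$ to $m$ independent taps, and their outputs form its codeword $x$. Only the codeword of the root is transmitted. All randomness other than the bits and the channel noise is part of the description of the code.

Whatever the children's codewords are, $\zeta$ is a standard Brownian motion in $\mathbb R^m$ sampled at the cuts. The \emph{decoding order} at a node is: the subtrees of the children $k<k_0$ in increasing order, then the node's own bits, then the remaining subtrees in increasing order.

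\section{Area vs Rate}

\begin{lem}[Area]\label{lem:area}
At an alive node, $\sum_k\sqrt{\cN_k}\le K\sqrt{\cN T/\chi}$. The loss $\cC-\ell\ln2-\sum_k\cC_k$ is at most $K\delta\cN$ at the root, and at most $K\chi^3\delta\cN$ elsewhere.
\end{lem}

\begin{proof}
Epoch $i$ contains at most $K\chi T\Sigma_*(e^i)/e^i$ layers. By Lemma~\ref{lem:contract}, this is at most $KT$ if $|i|\le\frac12\ln B$, and at most $K\chi T$ otherwise. In both cases it is at most $KTe^{\alpha|i|/4}$. Each of these layers has $\cN_k\le K\cN e^{-\alpha|i|}/(\chi T)$. Summing over $i$ gives the first claim, and it also gives
\[\sum_k\beta_k\cN_k\le K\sqrt{H\cN}\sum_ih(e^i)e^{-\alpha|i|/4}\le Kh(1)\,\delta\cN.\]
Here $h(1)\le K$ at the root and $h(1)\le\chi$ elsewhere.

Apart from the factors $1-K_1\beta_k$, whose cost we have just bounded, the children's budgets add up to
\[\frac12\int\Gamma_*\,\mathrm d\Sigma_*=\frac12\int\Gamma_*\,\mathrm dv-\frac12\int\Gamma_*\,\mathrm d(V\circ\Gamma_*)\ge\frac12\int\Gamma_*\,\mathrm dv-\ell\ln2.\]
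The integrals run over $[v^{(k_1)},v^{(0)}]$, and the inequality uses $\int_0^\infty\gamma|V'|=\int_0^\infty V$. By Lemma~\ref{lem:supply}, extending the last integral to $(0,\infty)$ changes it by $O(\delta\cN)$. At the root, it then equals $N(C-\iota(0))$, and $\iota(0)\le\sqrt\kappa$. Elsewhere, it equals $\frac12\int G(M+\chi^3\delta m)\,\mathrm dM$, where $M$ runs from $O(\kappa m)$ to $m$. This is at least $\cC-K\chi^3\delta\cN$.
\end{proof}

Every alive node will also spend $O(\delta\cN)$ bits on parity checks.

\begin{pro}[Code rate]\label{pro:rate}
The number of bits in the tree, minus $K\delta\cN$ for each alive node, is at least $NC(1-O(g))/\ln2$.
\end{pro}

\begin{proof}
Telescope Lemma~\ref{lem:area}. The root loses $O(gNC)$. An alive inner node loses $O(\chi_2^3\sqrt{E'\cN})$. A node that is not alive loses its budget, which is at most $2\cN$. If its depth is at most $L$, then $\cN\le\chi_2^{1/\alpha^2}\sqrt{E'\cN}$. If its depth is $L+1$, then $\cN\le KNC/\prod_j(\chi_jT_j)\le KE$. So every inner node loses at most $Kg^{-\alpha^2/50}\sqrt{E\cN}$.

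By Lemma~\ref{lem:area}, the sum of $\sqrt\cN$ over all inner nodes is at most $K\sqrt{NCT_1/\chi_1}=Kg^{\alpha^2/4}\sqrt{NC}$. So together they lose $o(\sqrt{ENC})=o(gNC)$.
\end{proof}

The rate is settled, and it remains to decode.

\chapter{Decoding One Node}\label{cha:node}

Fix an alive node whose supply curve $\Gamma$ is admissible, and let $\Sigma$ correspond to $\Gamma$. Interpolate $\zeta$ to a Brownian motion. This chapter proves the following theorem.

\begin{thm}[One node]\label{thm:node}
Let $u^{(k+1)}\le u'\le u\le u^{(k)}$ and $v\coloneqq\Sigma^{-1}(u)$. There is a randomized procedure, not depending on $u'$ and using $\poly(N)$ operations, with the following inputs: $A,\omega,\theta,y$; the vectors $\zeta(u^{(0)})-\zeta(u^{(i)})$ for $i\le k$; the vector $\zeta(u^{(k)})-\zeta(u)$; and, if $k\ge k_0$, the vector $w$. On an event $\cG_k$, apart from a negligible event, it outputs
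\begin{enumerate}
\item[(a)] a unit vector $f$ with $|\ip f{\zeta(u')/u'}|\ge(1-K\beta_k)\sqrt{\Gamma(v)}$;
\item[(b)] if the node is inner, a vector $\hat x$ with $\|x-\hat x\|^2\le M(v)+\chi^2\delta m$;
\item[(c)] if $k=k_0-1$, a vector $\hat w$ with $\|w-\hat w\|^2\le\delta^{1.4}\cN\min_iP_i$.
\end{enumerate}
The same coins are used for all $k$ and $u$. The event $\cG_k$ does not depend on $u$ or $u'$. It is determined by the coins, by $A,w,\omega,\theta,y$, and by $\zeta(u^{(i)})$ for $i\le k$. Finally, $\bigcap_k\cG_k$ has probability at least $1-Ke^{-H}$.
\end{thm}

The last sentence is what avoids a logarithmic factor. At the root, $H$ may be a constant, so we cannot take a union bound over the calls to the procedure.

Since $|\Sigma-\Sigma_*|=o(v/\chi)$, we have $v=(1+o(1))v^{(k)}$. Also, $u^{(k+1)}\ge v/(K\chi)$ and $E'\le\chi H$, so
\begin{equation}\label{eq:smallnoise}
\sqrt{E'/u^{(k+1)}}\le K\beta_k\sqrt{\Gamma(v)}.
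\end{equation}

\section{Probing a Gaussian Matrix}

Suppose that, given some initial data that include $\bw$ and $z$, the matrix $\bA$ is standard Gaussian conditioned on $\bA\bw=z$. Choose orthonormal vectors $f_t$ in its target and orthonormal vectors $e_t$ in its domain, in the order $f_1,e_1,f_2,\dots$, each as a function of the initial data and the past. Let $\Pi_t$ project onto the span of $e_1,\dots,e_t$, and $\Pi'_t$ onto the span of $f_1,\dots,f_t$. Put $c_t\coloneqq\ip\bw{e_t}$ and $v_t\coloneqq\|\Pi_t^\perp\bw\|^2=v_{t-1}-c_t^2$, and assume $v_t>0$.

\begin{lem}[Probing]\label{lem:probe}
On an enlarged probability space, there are standard Gaussian vectors $\psi_1,\varphi_1,\psi_2,\dots$, each independent of the initial data and of everything before it, such that
\[\Pi_{t-1}^\perp\bA^\top f_t=\Pi_{t-1}^\perp X_t,\qquad\Pi_t'^\perp\bA e_t=\Pi_t'^\perp Y_t.\]
Here $\rho_0\coloneqq z/v_0$, $b_t\coloneqq\ip{\rho_{t-1}}{f_t}-\ip{\psi_t}{\Pi_{t-1}^\perp\bw}/v_{t-1}$, and
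\begin{equation}\label{eq:ideal}
X_t\coloneqq b_t\bw+\psi_t,\quad Y_t\coloneqq c_t\rho_{t-1}+\sqrt{\frac{v_t}{v_{t-1}}}\,\varphi_t,\quad\rho_t\coloneqq\rho_{t-1}-\frac{c_t\varphi_t}{\sqrt{v_tv_{t-1}}}.
\end{equation}
\end{lem}

\begin{proof}
We maintain the following invariant. Given the past, the unexplored block $\bA_0=\Pi'^\perp\bA\Pi^\perp$ is standard Gaussian conditioned on $\bA_0\bw=v\Pi'^\perp\rho$.

Under the invariant, $\bA_0^\top f$ is $\ip\rho f\Pi^\perp\bw$ plus a standard Gaussian vector orthogonal to $\bw$ and to the earlier $e$'s. The rows orthogonal to $f$ are independent of it. Likewise, $\bA_0e$ has mean $c\,\Pi'^\perp\rho$ and covariance $(1-c^2/v)\Pi'^\perp$. Once it is revealed, the constraint on the remaining columns has right-hand side $\Pi'^\perp(v_{t-1}\rho_{t-1}-c_tY_t)=v_t\Pi'^\perp\rho_t$. Fill in the missing directions of $\psi_t$ and $\varphi_t$ with independent Gaussians.
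\end{proof}

Call $b_t$ and $c_t$ the \emph{amplitudes}, and put $\gamma_t\coloneqq\sum_{r\le t}b_r^2$. For $r\le t$ we have $\ip{\rho_{t-1}}{f_r}=b_r+d_{r,t}$, where
\begin{equation}\label{eq:drift}
d_{r,t}\coloneqq\frac{\ip{\psi_r}{\Pi_{r-1}^\perp\bw}}{v_{r-1}}-\sum_{r\le i<t}\frac{c_i\ip{\varphi_i}{f_r}}{\sqrt{v_iv_{i-1}}}.
\end{equation}

We will often \emph{freeze} the amplitudes. This means evaluating \eqref{eq:ideal} with the same $\bw,z,\psi,\varphi$ but with deterministic $b,c$. Then $\sum_{r\le t}b_rX_r$ is an observation of $\bw$ through a Gaussian channel of SNR $\gamma_t$. Also,
\[z=\mathsf p_t+v_t\rho_t,\qquad\mathsf p_t\coloneqq\sum_{r\le t}c_rY_r.\]
In our applications $v_0$ is deterministic and $z/\sqrt{v_0}$ is standard Gaussian. Each step of \eqref{eq:ideal} is an orthogonal transformation, so $Y_1,\dots,Y_t,\sqrt{v_t}\rho_t$ are independent standard Gaussian vectors. In particular, $(v_t\rho_t,z)$ is distributed as a Brownian motion at times $(v_t,v_0)$.

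\section{The Iteration}

Assume for now that $k<k_0$ and $v^{(k)}\le\delta^{-2}$. The other layers need no iteration and are treated in Section~\ref{sec:nodeproof}. Let layer $k$ lie in epoch $i$, and rescale $z$ so that $e^i$ becomes $1$. The quantities $n,h,\sigma$ keep their values from before the rescaling. Then $\cN/\Lambda\le n\le K\cN$, and all powers are at most $\Lambda/\cN$.

(Schedule.) Let $k'$ be the first layer of the epoch, and put $u_0\coloneqq u^{(k')}+1$. Pursue the targets $u^{(k')},\dots,u^{(k)},u$ in turn. In round $t$, decrease $u_{t-1}$ by $\Delta_t\coloneqq(u_{t-1}-\text{target})/\chi$ to obtain $u_t$. Drop a target as soon as $u_t$ is within $\delta^{1.05}$ of it. The last round is $t_1\le\Lambda$, and
\[\Delta_1=1/\chi,\qquad\Delta_{t+1}\ge(1-1/\chi)\Delta_t,\qquad\Delta_t\ge\delta^{1.1}.\]

Adding a known vector to $z$ amounts to shifting the dithers. So we may assume $z=Aw+\zeta(u_0)$, where the procedure supplies the increments of $\zeta$ above $u^{(k')}$ itself. It obtains the other increments $\zeta(u_{t-1})-\zeta(u_t)$ one at a time, by sampling Brownian bridges. Put
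\[\bw\coloneqq\bigl(w,\sqrt{\Delta_1},\dots,\sqrt{\Delta_{t_1}},\sqrt{u_{t_1}-u'},\sqrt{u'}\bigr).\]
Let $\bA$ be $A$ followed by the corresponding normalized increments of $\zeta$, so that $z=\bA\bw$. The procedure will not need the last two columns.

(Nominal values.) Put $\bar\gamma_0\coloneqq0$ and
\[\bar v_t\coloneqq V(\bar\gamma_t)+u_t,\quad\bar\gamma_{t+1}\coloneqq\Gamma(\bar v_t),\quad\bar b_t\coloneqq\sqrt{\bar\gamma_t-\bar\gamma_{t-1}},\quad\bar c_t\coloneqq\sqrt{\bar v_{t-1}-\bar v_t}.\]
The map $F\coloneqq V\circ\Gamma$ has slope in $[0,1-1/\chi]$. Hence $\bar c_{t+1}^2/\Delta_{t+1}\le\bar c_t^2/\Delta_t+1$, and so
\begin{equation}\label{eq:nominal}
\Delta_t\le\bar c_t^2\le\Lambda\Delta_t,\qquad\bar b_{t+1}^2\ge\cN\Delta_t/\Lambda,\qquad u_t\le\Sigma(\bar v_t)\le u_t+\bar c_t^2.
\end{equation}
The middle bound also holds for $t=0$, with $\Delta_0\coloneqq1$. We have $1/K\le\bar v_t\le\Lambda$ throughout.

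(Round $t$.) Start from $\tilde{\mathsf p}_0\coloneqq0$. Let $\mathbf d_t(\mathsf l)$ be the vector with entries $\sqrt{P_j}\tanh(\sqrt{P_j}\,\mathsf l_j)$ for $j\le\ell$, followed by $\sqrt{\Delta_1},\dots,\sqrt{\Delta_t}$, followed by zeros.
\begin{enumerate}
\item Compute $\hat S_t\coloneqq S_{\bar v_{t-1}}(\tilde{\mathsf p}_{t-1})+Z_t/\sqrt m$ coordinatewise, where $Z_t$ is fresh noise. Obtain $f_t$ from $\hat S_t$ by Gram--Schmidt.
\item Put $\tilde X_t\coloneqq\Pi_{t-1}^\perp\bA^\top f_t+\bar b_t\sum_{r<t}\bar c_re_r$.
\item Compute $\hat\bw_t\coloneqq\mathbf d_t(\sum_{r\le t}\bar b_r\tilde X_r)$. Obtain $e_t$ from $\hat\bw_t$ by Gram--Schmidt.
\item Put $\tilde Y_t\coloneqq\Pi_t'^\perp\bA e_t+\bar c_t\sum_{r\le t}\bar b_rf_r$ and $\tilde{\mathsf p}_t\coloneqq\sum_{r\le t}\bar c_r\tilde Y_r$.
\end{enumerate}
The outputs are $f\coloneqq\bar\gamma_{t_1}^{-1/2}\sum_r\bar b_rf_r$, the vector $\hat x\coloneqq\hat x_{\bar v_{t_1}}(\tilde{\mathsf p}_{t_1})$, and the first $\ell$ entries $\hat w$ of $\hat\bw_{t_1}$.

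The iteration imitates the ideal estimates
\[S_t^*\coloneqq S_{v_{t-1}}(\mathsf p_{t-1}),\qquad\bw_t^*\coloneqq\mathbf d_t\Bigl(\sum_{r\le t}b_rX_r\Bigr),\qquad x^*\coloneqq\hat x_{v_{t_1}}(\mathsf p_{t_1}).\]
For frozen amplitudes, these are the posterior means of $\rho_{t-1}$, $\bw$, and $x$.

\section{First-Order Noise}

Define
\[\Phi_t\coloneqq\|\bw-\bw_t^*\|^2-u_t-V(\gamma_t),\qquad\Psi_t\coloneqq2\ip{\rho_{t-1}}{S_t^*}-\|S_t^*\|^2-\Gamma(v_{t-1}).\]
For frozen amplitudes, each is a centered sum of independent terms. Let $\bar\Phi_t,\bar\Psi_t,\bar\bw_t^*$ be the values at $(\bar b,\bar c)$. The variables
\[Z_r'\coloneqq\ip{\psi_r}{\Pi_{r-1}^\perp\bw}/\sqrt{v_{r-1}},\qquad Z''_r\coloneqq\bar\gamma_r^{-1/2}\Bigl\langle\varphi_r,\sum_{i\le r}\bar b_if_i\Bigr\rangle\]
of the actual run are independent standard Gaussians. Put
\begin{gather*}
D_t\coloneqq\sum_{r\le t}\frac{\bar b_rZ'_r}{\sqrt{\bar v_{r-1}}}-\sum_{r<t}\frac{\bar c_r\sqrt{\bar\gamma_r}\,Z''_r}{\sqrt{\bar v_r\bar v_{r-1}}},\\
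\Theta_t\coloneqq\bar\Psi_t-2D_t,\qquad\bar\Xi_t\coloneqq V'(\bar\gamma_t)\Theta_t+\bar\Phi_t.
\end{gather*}

\begin{lem}[Size of the noise]\label{lem:noise}
Let $H\le H'\le\Lambda H$, and evaluate $n$ and $h$ at $\bar v_{t-1}$. With probability at least $1-Ke^{-H'}$, each of $\bar\Phi_t/\bar v_{t-1}$, $\bar\Psi_t/\bar\gamma_t$, $\Theta_t/\bar\gamma_t$, and $\bar\Xi_t/\bar v_{t-1}$ has absolute value at most
\[K\sqrt{hH'/n}+\Lambda H'/n.\]
Let $t'>t$ with $\Delta\coloneqq\ln(\bar v_{t-1}/\bar v_{t'-1})\le3$. Then the same bound holds for their increments from $t$ to $t'$, with the first term multiplied by $\sqrt{\Delta\ln(9/\Delta)}$.
\end{lem}

\begin{proof}
Rescale so that $\bar v_{t-1}=1$. Then $\gamma\coloneqq\bar\gamma_t\asymp n$. Primes refer to round $t'$.

(Variance of $\bar\Phi$.) By \eqref{eq:mmse}, $\mmse\le2|\mmse'|$ and $x|\mmse'(x)|\le K|\mmse'(x/2)|$. So the variance is at most $4\sum P_j^2\mmse(P_j\gamma)\le8|V'(\gamma)|\le K/n$. The posterior means form a martingale, so the increment has variance at most
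\[16\sum_jP_j^2\bigl(\mmse(P_j\gamma)-\mmse(P_j\gamma')\bigr)\le K\Delta|V'(\gamma/2)|\le K\Delta/n.\]

(Variance of $\bar\Psi$.) If $U_1,U_2$ have bounded sub-Gaussian norms, then truncating $U_1$ gives $\EE U_1^2U_2^2\le K\EE U_2^2\ln(K/\EE U_2^2)$. A summand of $\bar\Psi$ is $S(2\rho-S)$. Here $\rho$ is Gaussian, $S$ is a conditional expectation of $\rho$, and $\EE S^2\asymp n/m$. Since $\ln(Km/n)\le Kh$, the variance is at most $Khn$.

The increment of a summand is $(S'-S)(2\rho'-S-S')+2S(\rho'-\rho)$. Both $\rho$ and $S$ are martingales in $t$, so $\EE(S'-S)^2=(\gamma'-\gamma)/m\le K\Delta n/m$. Also, $\rho'-\rho$ is independent of $S$ and has variance $O(\Delta)$. So the increment of $\bar\Psi$ has variance at most $Khn\Delta\ln(9/\Delta)$.

(Variance of $D$.) This Gaussian process has independent increments. Its variance telescopes to $\bar\gamma_t/\bar v_{t-1}\asymp n$, so its increment has variance $O(\Delta n)$.

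(Tails.) The summands of $\bar\Phi$ are at most $\Lambda/n$. Any summand $U$ of $\bar\Psi$ or of its increment obeys $|U|\le\Lambda(1+|\rho|+|\rho'|)$, by Lemma~\ref{lem:tap}. Hence $\EE U^2e^{|U|/\Lambda}\le3\EE U^2+g^{30}$ for a larger $\Lambda$, and $mg^{30}\le H$. Bernstein's inequality now gives the stated tails. Finally, the normalizing factors and $V'(\bar\gamma_t)\bar\gamma_t/\bar v_{t-1}=O(1)$ change by $O(\Delta)$ on their own scales, and this does not affect the bounds.
\end{proof}

\section{From Nominal to Actual}

Put $\eta\coloneqq\delta^{3/4}$ and $\epsilon_t\coloneqq v_t-\bar v_t$, so that $\epsilon_0=0$. Define the \emph{defect}
\[\Xi_t\coloneqq\epsilon_t-F'(\bar v_{t-1})\epsilon_{t-1}.\]
Call an event \emph{rare} if its probability is at most $Ke^{-\chi H}$. Rare events are negligible.

\begin{lem}[Tracking]\label{lem:track}
Outside a rare event, for all $t\le t_1$,
\begin{gather}
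|b_t-\bar b_t|\le\eta\sqrt\cN,\qquad|c_t-\bar c_t|\le\eta,\label{eq:box}\\
|\epsilon_t|\le\Lambda\delta,\quad\gamma_t=\Gamma(v_{t-1})+\Theta_t+O(\Lambda\eta^2\cN),\quad\Xi_t=\bar\Xi_t+O(\Lambda\eta^2).\notag
\end{gather}
Moreover, $\|\hat\bw_{t_1}-\bar\bw_{t_1}^*\|\le\Lambda\eta$. At an inner node, $\|x-\hat x\|^2\le M(v_{t_1})+4\delta m$.
\end{lem}

\begin{proof}
(Bound the Gaussians.) Put $\varphi_0\coloneqq z/\sqrt{v_0}$. Outside a rare event,
\[\|\psi_t\|^2\le K\cN,\qquad\|\varphi_t\|^2,\|Z_t\|^2\le Km,\qquad\sum_ja_j^2(1+\varphi_{t,j}^2)\le K\cN.\]
The last bound uses that the $a_j$ are independent of the $\varphi$'s. Also, each of the at most $\Lambda$ inner products used below between some $\psi_t$ or $\varphi_t$ and an earlier unit vector is at most $\Lambda\sqrt H=\Lambda\delta\sqrt\cN$. So $|d_{r,t}|\le\Lambda\delta\sqrt\cN$. By Lemma~\ref{lem:noise} and \eqref{eq:nominal}, we may further assume that
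\begin{equation}\label{eq:crude}
|\bar\Xi_t|,\frac{|\Theta_t|}\cN\le\Lambda\delta,\qquad|\bar\Xi_{t+1}-\bar\Xi_t|,\frac{|\Theta_{t+1}-\Theta_t|}\cN\le\Lambda\delta\sqrt{\Delta_t}.
\end{equation}

(Freeze the amplitudes.) By Lemma~\ref{lem:probe}, the vectors $\hat\bw_t$ and $e_t$ are fixed functions of $X_1,\dots,X_t$. Likewise, $\tilde{\mathsf p}_{t-1}$, $\hat S_t$, and $f_t$ are fixed functions of $Y_1,\dots,Y_{t-1}$, of $(\omega,\theta,y)$, and of the noises $Z_r$. So they are defined for any frozen $(b,c)$ in the box \eqref{eq:box}. I claim that outside a rare event, simultaneously for all such $(b,c)$ and all $t$,
\begin{gather}
|\ip{\bw-\bw_t^*}e|\le\Lambda\delta(\|e\|+\delta)\quad\text{for }e\in\{e_1,\dots,e_t,\Pi_t^\perp\bw_t^*\},\label{eq:u1}\\
|\ip{\rho_{t-1}-S_t^*}{e}|\le\Lambda\delta\sqrt\cN(\|e\|+1)\quad\text{for }e\in\{f_1,\dots,f_t,\Pi_t'^\perp S_t^*\},\label{eq:u2}\\
|\Phi_t-\bar\Phi_t|\le\Lambda\eta\delta,\qquad|\Psi_t-\bar\Psi_t|\le\Lambda\eta\delta\cN,\label{eq:u3}
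\end{gather}
and, at an inner node,
\begin{equation}\label{eq:u4}
\|x-x^*\|^2\le M(v_{t_1})+\delta m,\qquad|\ip{x-x^*}{\hat x-x^*}|\le\delta m.
\end{equation}

First fix $(b,c)$. Given the observations, the errors $\bw-\bw_t^*$, $\rho_{t-1}-S_t^*$, and $x-x^*$ have independent centered coordinates on the supports of the test vectors, and the test vectors are known. The sub-Gaussian norms of these coordinates are at most $\Lambda/\sqrt\cN$, $\Lambda$, and $K$, respectively. Hoeffding's inequality gives \eqref{eq:u1}, \eqref{eq:u2}, and \eqref{eq:u4}. For the last one we use $\cN\le K\kappa m$ and $\EE\|x-x^*\|^2\le M(v_{t_1})$. Before centering, the summands in \eqref{eq:u3} are bounded by $\Lambda\eta\cN^{-1}(1+\sum_r|\psi_{r,j}|)$ and by $\Lambda\eta a_j(1+\sum_r\varphi_{r,j}^2)$. So Bernstein's inequality gives \eqref{eq:u3}. In each case the failure probability can be made $e^{-\Lambda'H}$, for any prescribed $\Lambda'=\delta^{-O(\alpha)}$.

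Now take a union bound over a grid of mesh $N^{-\Lambda}$, which has at most $e^{\Lambda H}$ points. The Gram--Schmidt residual of $\hat\bw_t$ is always at least $\sqrt{\Delta_t}$, because of its new coordinate. At each grid point, the residual of $\hat S_t$ is at least $1/2$ except with probability $e^{-m/K}$, because of $Z_t$. So, by Lemma~\ref{lem:tap}, each round magnifies a small change of $(b,c)$ by at most $\poly(N)$. There are at most $\Lambda$ rounds, so a fine enough grid proves the claim on the whole box.

(Compare with the ideal.) We prove \eqref{eq:box} for the actual amplitudes by induction along $b_1,c_1,b_2,\dots$. Each step uses the hypothesis only for earlier amplitudes. We have
\begin{align*}
X_r-\tilde X_r&=\sum_{i<r}\bigl(b_rc_i-\bar b_r\bar c_i+\ip{\psi_r}{e_i}\bigr)e_i,\\
Y_r-\tilde Y_r&=\sum_{i\le r}\bigl(c_r(b_i+d_{i,r})-\bar c_r\bar b_i+\sqrt{v_r/v_{r-1}}\,\ip{\varphi_r}{f_i}\bigr)f_i.
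\end{align*}
Both have norm at most $\Lambda\eta\sqrt\cN$. Also $\mathsf p_t-\tilde{\mathsf p}_t=\sum(c_r-\bar c_r)Y_r+\sum\bar c_r(Y_r-\tilde Y_r)$. The map $\mathbf d_t$ is $(\Lambda/\cN)$-Lipschitz. So Lemma~\ref{lem:tap} and the first paragraph give
\begin{equation}\label{eq:close}
\|\hat S_t-S_t^*\|\le\Lambda\eta\sqrt\cN,\qquad\|\hat\bw_t-\bw_t^*\|\le\Lambda\eta.
\end{equation}
The first bound needs only the amplitudes before $b_t$. The second needs only those before $c_t$.

(Apply Pythagoras.) For any orthogonal projection $\Pi$ and vectors $U,U^*$,
\[\|\Pi^\perp U\|^2=\|U-U^*\|^2-\|\Pi(U-U^*)\|^2+2\ip{U-U^*}{\Pi^\perp U^*}+\|\Pi^\perp U^*\|^2.\]
Since $\hat\bw_t$ lies in the range of $\Pi_t$, we have $\|\Pi_t^\perp\bw_t^*\|\le\Lambda\eta$. So \eqref{eq:u1} and \eqref{eq:u3} give
\begin{equation}\label{eq:col}
v_t=V(\gamma_t)+u_t+\bar\Phi_t+O(\Lambda\eta^2).
\end{equation}
The error is quadratic in $\eta$, and this is what lets the induction close. In the same way,
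\[\sum_{r\le t}(b_r+d_{r,t})^2=\|\Pi'_t\rho_{t-1}\|^2=\Gamma(v_{t-1})+\bar\Psi_t+O(\Lambda\eta^2\cN).\]
By \eqref{eq:drift}, $\sum_r\bar b_rd_{r,t}=D_t+O(\Lambda\eta\delta\cN)$. Therefore
\begin{equation}\label{eq:row}
\gamma_t=\Gamma(v_{t-1})+\Theta_t+O\bigl(\Lambda\eta^2\cN+\Lambda\delta\sqrt\cN\,|b_t-\bar b_t|\bigr).
\end{equation}
Gram--Schmidt makes $\ip{\hat\bw_t}{e_t}$ and $\ip{\hat S_t}{f_t}$ positive. So $c_t\ge-\Lambda\eta$ and $b_t\ge-\Lambda\eta\sqrt\cN$. By \eqref{eq:nominal}, it follows that
\begin{equation}\label{eq:sign}
c_t+\bar c_t\ge\sqrt{\Delta_t}/2,\qquad b_t+\bar b_t\ge\sqrt{\cN\Delta_{t-1}}/\Lambda.
\end{equation}

(Close the induction.) Suppose the amplitudes up to $b_t$ obey \eqref{eq:box}. Expand \eqref{eq:col} and \eqref{eq:row} around the nominal values, using $|\Gamma''|\le\Lambda\cN$ and $|V''|\le\Lambda/\cN^2$. This gives $\Xi_r=\bar\Xi_r+O(\Lambda\eta^2)$ for $r\le t$. By \eqref{eq:crude}, $|\epsilon_r|\le\Lambda\delta$.

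Subtract two consecutive instances of $\epsilon_r=F'(\bar v_{r-1})\epsilon_{r-1}+\Xi_r$. The slope changes by at most $\Lambda\Delta_r$, and $\eta^2\le\delta^{0.95}\sqrt{\Delta_r}$. So, for $r<t$,
\[|\epsilon_{r+1}-\epsilon_r|\le(1-1/\chi)|\epsilon_r-\epsilon_{r-1}|+\Lambda\delta^{0.95}\sqrt{\Delta_r}.\]
Divide by $\sqrt{\Delta_{r+1}}\ge(1-1/\chi)\sqrt{\Delta_r}$ and sum over $r$. We obtain
\[|c_t^2-\bar c_t^2|=|\epsilon_t-\epsilon_{t-1}|\le\Lambda\delta^{0.95}\sqrt{\Delta_t}.\]
By \eqref{eq:sign}, $|c_t-\bar c_t|\le\Lambda\delta^{0.95}\le\eta$. Next, expand \eqref{eq:row} at rounds $t+1$ and $t$, and subtract:
\[|b_{t+1}^2-\bar b_{t+1}^2|\le\Lambda\cN\delta^{0.95}\sqrt{\Delta_t}+\Lambda\delta\sqrt\cN\,|b_{t+1}-\bar b_{t+1}|.\]
For $t=0$ this follows from \eqref{eq:row} alone, which starts the induction. By \eqref{eq:sign} and $\sqrt{\Delta_t}\ge\delta^{0.55}$, the last term can be absorbed on the left. So $|b_{t+1}-\bar b_{t+1}|\le\Lambda\delta^{0.95}\sqrt\cN\le\eta\sqrt\cN$. Only \eqref{eq:box} is carried from one step to the next, so the factors $\Lambda$ do not accumulate.

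(Outputs.) The argument for \eqref{eq:close} also gives $\|\bw_{t_1}^*-\bar\bw_{t_1}^*\|\le\Lambda\eta$ and $\|\hat x-x^*\|^2\le\Lambda\eta^2m\le\delta m$. Combine these with \eqref{eq:close} and \eqref{eq:u4}.
\end{proof}

\section{Chapter Conclusion}\label{sec:nodeproof}

\begin{proof}[Proof of Theorem~\ref{thm:node}]
(Define events.) Consider first a layer that uses the iteration. Evaluate $h$ and $\sigma$ at its epoch. Call round $t$ \emph{late} if $\bar v_{t-1}\le3$. Let $\cG_k$ be the event that $|\Xi_t|\le K\sigma$ in all late rounds up to the one in which the target $u^{(k)}$ is dropped. These rounds are the same for all $u,u'$ and for all later layers of the epoch. Their defects are determined by the data listed in the theorem.

(Bound all $\cG_k$ at once.) Within an epoch the events are nested, so it suffices to treat the last layer. Index the late rounds by $\ln\bar v_{t-1}$, which ranges over an interval of length at most $3$, and chain dyadically. At scale $2^{-r}$ there are $O(2^r)$ links. Apply Lemma~\ref{lem:noise} to each with $H'=hH+2r$. After $O(\ln(1/\delta))$ scales, all rounds are separated. So, with probability at least $1-Ke^{-hH}$,
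\[\max_{t\text{ late}}|\bar\Xi_t|\le K\sum_{r\ge0}\sqrt{(r+1)2^{-r}h(hH+2r)/n}+\Lambda\delta^2\le K\sigma.\]
Lemma~\ref{lem:track} transfers this bound to $\Xi_t$. In epoch $i$ we have $h\ge2+|i|$, and there are $O(\ln(1/g))$ epochs. So the failure probabilities $Ke^{-hH}+Ke^{-\chi H}$ add up to at most $Ke^{-H}$.

(Treat the last target.) In the remaining rounds, $\ln\bar v_{t-1}$ moves by $O(1/T)$. Chain over these rounds alone, with $H'=E'+2r$. Outside a negligible event, $\bar\Xi_t$ oscillates by at most $K\sqrt{(\ln T/T)hE'/n}+\Lambda\delta^2\le K\sigma$, because $E'\le\sqrt T\,H$. So on $\cG_k$ we have $|\Xi_t|\le K\sigma$ in all late rounds.

While the first target is pursued, \eqref{eq:nominal} gives $\bar v_t\le2+\Lambda(1-1/\chi)^t$. That pursuit lasts until $(1-1/\chi)^t\le\delta^{1.05}$. So the error $\epsilon_t=O(\Lambda\delta)$ inherited from the early rounds is damped by a factor $\Lambda\delta^{1.05}$. Summing the late defects against powers of $1-1/\chi$ gives $|\epsilon_t|\le K\beta_k$ for $t\in\{t_1-1,t_1\}$. For these two rounds, $\bar v_t=v+O(\delta)$ by \eqref{eq:nominal}. Lemmas~\ref{lem:track} and~\ref{lem:noise}, the latter with $H'=E'$, now give
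\[v_{t_1}=(1+O(\beta_k))v,\qquad\gamma_{t_1},\bar\gamma_{t_1}=(1+O(\beta_k))\Gamma(v).\]

(Read off the outputs.) No $e_r$ touches the last coordinate of $\bw$. On that coordinate, Lemma~\ref{lem:probe} gives
\[\ip f{\zeta(u')/u'}=\bar\gamma_{t_1}^{-1/2}\sum_r\bar b_rb_r+Z/\sqrt{u'}.\]
We have $2\sum\bar b_rb_r=\bar\gamma_{t_1}+\gamma_{t_1}-O(\Lambda\eta^2\cN)$. Together with \eqref{eq:smallnoise}, this proves (a).

For (b), use Lemma~\ref{lem:track} and $\beta_kvM'(v)\le K\chi h\delta m=o(\chi^2\delta m)$.

For (c), Lemma~\ref{lem:contract} gives $V(\bar\gamma_{t_1})\le K\delta^{10}$. The squared error of $\bar\bw_{t_1}^*$ on the first $\ell$ coordinates has this mean, and it is a sum of independent terms in $[0,\Lambda/\cN]$. So it is at most $\Lambda\delta^2$ outside a rare event. Thus $\|w-\hat w\|^2\le\Lambda\eta^2$, whereas $\cN\min P_j\ge1/\Lambda$ in this epoch.

(Treat the extreme layers.) If $k\ge k_0$, subtract $Aw$ and the known interference from $z$. If $v^{(k)}>\delta^{-2}$, subtract only the known interference. What remains is a Gaussian vector $r$ of variance $\tilde v=u$ or $\tilde v=u+V(0)$, respectively. In both cases $\tilde v=(1+O(\delta))v$. Let $p=z-r$ and $S=S_{\tilde v}(p)$. Output $f=S/\|S\|$ and $\hat x=\hat x_{\tilde v}(p)$, and let $\cG_k$ be the sure event.

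The bound on $\bar\Psi$ in Lemma~\ref{lem:noise} did not use the range of $v$. With $H'=E'$, it gives
\[\ip f{r/\tilde v}^2\ge2\ip{r/\tilde v}S-\|S\|^2\ge(1-K\beta_k)\Gamma(v).\]
The vector $\zeta(u')/u'-r/\tilde v$ is Gaussian with variance at most $1/u'$, and it is independent of $f$. So (a) follows from \eqref{eq:smallnoise}. Part (b) is Hoeffding's inequality.
\end{proof}

The next chapter lets a node exchange estimates with its children.

\chapter{Decoding the Tree}\label{cha:whole}

\section{Advice and Smoothing}

An \emph{advised procedure} uses $\poly(N)$ operations and reads an extra string of $O(\log N)$ bits, with an absolute implied constant. It \emph{succeeds} if at least one string leads to the desired output. The final decoder will try all strings. In the analysis, we may therefore hand a procedure a bounded number of real numbers to polynomial precision, even if they depend on the transmitted data.

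Our guarantees hold for exact Gaussian inputs with fixed parameters. The following lemma extends them to approximate inputs with adaptive parameters.

\begin{lem}[Smoothing]\label{lem:smooth}
Let $(O_i,U_i)_{i\in I}$ be finitely many random pairs with $U_i\in\mathbb R^d$, and let $\varsigma_i>0$. Let $\hat\imath\in I$ and $\tilde U\in\mathbb R^d$ be random, and let $Z$ be independent of all of these. Suppose that $\Pr\{(O_i,U_i+\varsigma_iZ)\in\mathcal B_i\}\le\varepsilon_0$ for each $i$. Then
\[\Pr\bigl\{\|\tilde U-U_{\hat\imath}\|\le\varsigma_{\hat\imath}\text{ and }(O_{\hat\imath},\tilde U+\varsigma_{\hat\imath}Z)\in\mathcal B_{\hat\imath}\bigr\}\le|I|\sqrt{e\varepsilon_0}.\]
\end{lem}

\begin{proof}
Condition on everything but $Z$. A shift of $Z$ by a vector of norm at most $1$ has a likelihood ratio with second moment at most $e$. Apply Cauchy--Schwarz on each event $\{\hat\imath=i\}$ and sum over $i$.
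\end{proof}

\section{Parent vs Child}

Fix an alive node with an admissible supply curve, and an alive child $k$. Assume that all bits preceding the subtree of this child are known. The parent can then re-encode the earlier children, so it has every input of Theorem~\ref{thm:node} except $\zeta(u^{(k)})-\zeta(u)$.

\begin{lem}[Exchange]\label{lem:exchange}
There is a constant $K_2$, not depending on $K_1$, with the following property. Let $t_2\coloneqq\lceil4/\tau\rceil$ and $u_0\coloneqq u^{(k)}$. For $1\le t\le t_2$, let $s_t,\xi_t,u_t$ be deterministic numbers such that
\begin{itemize}
\item $0<s_t\le(1-K_2\beta_k)\,p_k\,\Gamma(\Sigma^{-1}(u_{t-1}))$;
\item at SNR $s_t$, an advised procedure of the child estimates $x^{(k)}$ with squared error at most $\xi_t$, apart from a negligible event;
\item $u_t=\min\bigl(u^{(k)},\,u^{(k+1)}+p_k\xi_t+g^2u^{(k)}\bigr)$.
\end{itemize}
Then on $\cG_k$, apart from a negligible event, an advised procedure of the parent achieves Theorem~\ref{thm:node}(b) with $u=u_{t_2}$. In the same sense, it achieves whatever a given advised procedure of the child achieves at SNR $s_{t_2}$.
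\end{lem}

\begin{proof}
(Set up the probing.) Apply Lemma~\ref{lem:probe} to
\[\bw=\bigl(\sqrt{p_k}\,x^{(k)},\sqrt{u^{(k+1)}}\bigr),\quad\bA=\bigl(A_k,\ \zeta(u^{(k+1)})/\sqrt{u^{(k+1)}}\bigr),\quad z=\zeta(u^{(k)}).\]
The initial data consist of everything in the subtree of the child, the parent's codeword, and the data that determine $\cG_k$. They depend on $\bA$ only through $z$. Every $e_t$ will vanish on the last coordinate. So the last column is never needed, and $v_t\ge u^{(k+1)}$.

Let $K_3$ be a large absolute constant. The advice gives the amplitudes, rounded toward zero to multiples $b',c'$ of $N^{-K_3}$. To the same precision, it gives the coefficients of $\Pi_{t-1}X_t$ and $\Pi'_tY_t$ in the bases $e_r$ and $f_r$. These are boundedly many numbers, and outside a negligible event they are at most $\poly(N)$. So the procedure can compute the vectors $X_t,Y_t$ frozen at $(b',c')$, up to error $N^{-K_3/2}$.

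We show by induction that $v_t\le u^{(k+1)}+p_k\xi_t$.

(Call the parent.) At step $t$, let $u=u_{t-1}$. Let $v',\rho',\mathsf p'$ be the values of $v_{t-1},\rho_{t-1},\mathsf p_{t-1}$ frozen at $c'$. If $u=u^{(k)}$, the missing input of Theorem~\ref{thm:node} is zero. Otherwise $u-v'\ge g^2u^{(k)}/2$, and we supply the bridge sample
\[\varpi\,\mathsf p'+\sqrt{\varpi(u-v')}\,Z,\qquad\varpi\coloneqq\frac{u^{(k)}-u}{u^{(k)}-v'},\]
using the computed approximation of $\mathsf p'$. For each fixed $c'$, the exact sample and $\rho'$ have the same joint law with the parent's data as $\zeta(u^{(k)})-\zeta(u)$ and $\zeta(v')/v'$. So Theorem~\ref{thm:node} applies with $u'=v'$. There are $\poly(N)$ values of $c'$. By Lemma~\ref{lem:smooth}, or by a union bound when $u=u^{(k)}$, the conclusions of the theorem hold for the actual call.

Obtain $f_t$ from the output $f$ by Gram--Schmidt. If the residual is below $N^{-K_3}$, the advice names a coordinate vector to use instead. In either case,
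\[\|\Pi'_t\rho_{t-1}\|\ge(1-K\beta_k)\sqrt{\Gamma(\Sigma^{-1}(u))}.\]
By \eqref{eq:drift}, $|d_{r,t}|\le K\sqrt{E'/u^{(k+1)}}$ outside a negligible event. So \eqref{eq:smallnoise} gives
\[\gamma'\coloneqq\sum_{r\le t}b_r'^2\ge(1-K\beta_k)\,\Gamma(\Sigma^{-1}(u)).\]

(Call the child.) For each fixed $b'$, the first $m_k$ coordinates of the frozen vector $\sqrt{s_t/p_k}\,\sum_rb'_rX_r/\gamma'$ are $\sqrt{s_t}\,x^{(k)}$ plus Gaussian noise that is independent of the child's data. The variance of this noise is $s_t/(p_k\gamma')$, which is at most $1-\beta_k$ if $K_2$ is large. Add fresh noise to bring the variance up to $1$, and run the child's procedure. By Lemma~\ref{lem:smooth}, it succeeds apart from a negligible event. Append its successful advice to ours.

Obtain $e_t$ from the child's estimate by Gram--Schmidt, with the same fallback. Then $v_t\le u^{(k+1)}+p_k\xi_t$. The fallback may add $N^{-K_3/2}$ to this bound, which the margin $g^2u^{(k)}$ absorbs. After step $t_2$, one more call to the parent gives (b).
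\end{proof}

Fix $K_1\coloneqq K_2+2$.

\section{From Leaves to Root}

Choose an alive node as the \emph{target}, and assume that all bits preceding its bits in the decoding order are known. To \emph{hit} the target is to output a vector that satisfies Theorem~\ref{thm:node}(c) for it.

\begin{pro}[Promises are kept]\label{pro:recur}
Every inner node on the path from the target to the root has an operating point $\xi_*\in[0,m]$ with the following property. Let $0\le\lambda\le g^{\tau/2}/\chi$, and let the SNR be $s=(1-\lambda)G(\xi_*)$. Then, apart from a negligible event, advised procedures
\begin{enumerate}
\item[(i)] estimate the node's codeword with squared error at most $\xi_*+K\chi\lambda m$;
\item[(ii)] hit the target, if $\lambda=0$.
\end{enumerate}
At the root, (ii) holds on $\bigcap_k\cG_k$, apart from a negligible event.
\end{pro}

\begin{proof}
We use induction upward along the path. The supply curves in the statement are admissible by Lemma~\ref{lem:supply}. At an inner node, the complement of $\bigcap_k\cG_k$ is negligible. At the root, take $\lambda=0$.

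(Select the operating point.) If the node is the target, put $k\coloneqq k_0-1$ and $u_*\coloneqq u^{(k_0)}$. Otherwise, let child $k$ lie on the path, with operating point $\xi_*'$ and parameter $\chi'$, and put $u_*\coloneqq u^{(k+1)}+p_k\xi_*'$. In both cases put $v_*\coloneqq\Sigma_*^{-1}(u_*)$. At an inner node put
\[\xi_*\coloneqq\min\bigl(m,\ M(v_*)+\chi^3\delta m\bigr).\]
Then $\Gamma(v_*)=(1-\lambda+O(g^8))\Gamma_*(v_*)$. For $u_*\le u\le u^{(k)}$, write $\epsilon(u)\coloneqq\chi(u-u_*)/v_*$, which is at most $K/T$. By Lemma~\ref{lem:contract},
\begin{equation}\label{eq:lag}
\Sigma^{-1}(u)\le v_*\bigl(1+K\chi(\lambda+g^8)+\epsilon(u)\bigr).
\end{equation}
If $\xi_*=m$, the zero vector proves (i). Otherwise, since $vM'\le Km$, claim (i) follows from Theorem~\ref{thm:node}(b) at any $u$ with $\epsilon(u)\le K\chi(\lambda+g^2)$.

(Easy cases.) If the node is the target, all inputs for $u=u_*$ are known, and Theorem~\ref{thm:node} gives both claims. If it is not the target and $\chi\lambda>1/T$, then $u=u^{(k)}$ suffices for (i).

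(Iterate the exchange.) In the remaining case, apply Lemma~\ref{lem:exchange} with $s_t=(1-\lambda'_t)G_k(\xi_*')$. Recall that $G_k(\xi'_*)=(1-K_1\beta_k)p_k\Gamma_*(v_*)$. By \eqref{eq:lag} and the choice of $K_1$, the first condition of the lemma holds with
\[\lambda'_t\coloneqq\bigl(K\chi\lambda+K\epsilon(u_{t-1})-\beta_k\bigr)^+.\]
This is at most $K/T\le g^{\tau/2}/\chi'$. So the induction hypothesis supplies the second condition, with $\xi_t=\xi'_*+K\chi'\lambda'_tm_k$. Since $p_km_k=v^{(k)}/(\chi T)$ and $\chi'/T\le g^\tau$, we get
\[\epsilon(u_t)\le Kg^\tau\lambda'_t+K\chi g^2,\qquad\lambda'_{t+1}\le\bigl(K\chi\lambda+g^{\tau/2}\lambda'_t-\beta_k/2\bigr)^+.\]
As $\beta_k\ge g$, it follows that $\lambda'_{t_2}\le2K\chi\lambda$. This gives (i). If $\lambda=0$, then $\lambda'_{t_2}=0$. In that case the child hits the target at SNR $s_{t_2}$, and so does the parent.

Both the depth and $t_2$ are absolute constants. So the advice has $O(\log N)$ bits in total, and the failure events remain negligible.
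\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(Add parity checks.) At each alive node, put $r\coloneqq\lceil2\delta^{1.4}\cN\rceil$. I use the following fact \cite{SS}. Suppose that in a bipartite graph of left degree $d$, every nonempty set $S$ of at most $2r$ left vertices has more than $\frac34d|S|$ neighbors. Then bit flipping recovers any pattern of at most $r$ errors from its syndrome, in polynomial time. A random graph with $\ell$ left vertices, a suitable $d=O(\ln(\ell/r))$, and $O(r\ln(\ell/r))\le\delta\cN$ right vertices has this property.

For now, give the decoder this syndrome of the node's bits, together with $\lceil E'\rceil\le K\delta\cN$ uniformly random parities of them.

(Decode.) Visit the targets in the decoding order. For each one, run the root's procedure of Proposition~\ref{pro:recur} with every advice string. Round each output to signs and correct it with the syndrome. Keep a candidate that passes the random parities.

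Consider a stage at which the earlier bits are correct. A hit has at most $\delta^{1.4}\cN$ wrong signs, so it produces the true bits. The list has $\poly(N)$ candidates and is independent of the random parity matrix, so it is negligible that a wrong candidate passes. There are $\poly(N)$ stages, and they all share the root's event $\bigcap_k\cG_k$. Hence the error probability is at most $Ke^{-E}+\exp(-E'/K)=O(e^{-E})$.

(Truncate the reals.) Outside a negligible event, all Gaussian variables are at most $\poly(N)$ and all frequencies obey $|\ln\omega|\le N^2$. The phases are uniform, so we may also assume that each is at least $2^{-N}$ away from the ends of the arcs. Then an encoder with $\poly(N)$ bits of precision produces the same codewords at all nodes.

With a successful advice string, the decoder's procedure is a fixed sequence of $\poly(N)$ operations. These are sums, products, evaluations of $\tanh$, $S_v$, and $\hat x_v$, and normalizations of vectors of norm at least $1/\poly(N)$. Near the values that occur, each operation is $2^{\poly(N)}$-Lipschitz. Each can be computed to $\poly(N)$ bits in polynomial time; for $S_v$ and $\hat x_v$, use the series for the wrapped Gaussian or its Fourier dual. So $\poly(N)$ bits of precision change a hit by at most $2^{-N}$, which the choice of $r$ tolerates. Runs that overflow are discarded. The design parameters are wired into the circuits.

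(Fix the code.) By averaging, we can fix all randomness other than the bits and the channel noise, and also fix the values of all parity checks, without increasing the error probability. The bits are then uniform on an affine subspace over $\mathbb F_2$. Map messages onto this subspace by an affine bijection. By Proposition~\ref{pro:rate}, the rate is at least $C-O(g)$. Finally, take $E=\ln(K/\varepsilon)$ with $K$ large. Then $P_{\mathrm e}\le\varepsilon$ and $g=O(\sqrt{\ln(1/\varepsilon)/N})$.
\end{proof}

\section{What Is Left}

Two questions remain open. The first is whether polynomial complexity is compatible with the exact constant, that is, with $-\ln P_{\mathrm e}\sim N(C-R)^2/(2V_W)$. In the present code, the inner nodes lose only $o(gN)$ nats, so the constant is decided at the root. The root pays for the fluctuation of each epoch separately, whereas a random code pays only for their sum. I do not know how to pool these fluctuations.

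The second is whether the hypotenuse can be reached with the $O(N\log N)$ complexity that polar codes enjoy inside the triangle.

\end{document}
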